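\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Y}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Controllability of the porous medium equation]{Carleman estimates and global exact controllability of the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the porous medium equation, in a smooth bounded domain of any dimension, can be driven from every initial state exactly onto every trajectory which fills the domain. The time and the control region are arbitrarily small. The local part of the proof rests on a degenerate Carleman estimate whose weight is not adapted to the diffusion coefficient. The global part is an approximate controllability theorem, obtained from oscillating solutions given by the Borsuk--Ulam theorem.
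\end{abstract}
\maketitle

\section{Introduction}
We consider the controlled porous medium equation
\begin{align}
&u_t-\Delta\Phi(u)=h(t,x)1_\omega, &&(t,x)\in(0,T)\times\Omega,\label{eq1}\\
&u(t,x)=0, &&(t,x)\in(0,T)\times\partial\Omega,\\
&u(0,x)=u_0(x), &&x\in\Omega,\label{eq3}
\end{align}
where $\Phi(u)=|u|^{m-1}u$ with $m>1$, $\Omega\subset\R^n$ is a bounded connected open set with smooth boundary, $n\ge1$, and $\omega\subset\Omega$ is open and nonempty. Controls $h$ are always bounded functions. A \emph{trajectory} is a solution with $h=0$. Writing $d(x)=\operatorname{dist}(x,\partial\Omega)$, we say that a trajectory $\bar u$ \emph{fills $\Omega$ at time $t_0$} if
\begin{equation}\label{fill}
\Phi(\bar u(t_0,x))\ge c_0\,d(x)\quad\text{in }\Omega,\quad\text{for some }c_0>0 .
\end{equation}
Every nonnegative nonzero trajectory does so after a finite time \cite{AP}. We ask whether one can choose $h$ so that $u(T)=\bar u(T)$.

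For the heat equation the answer is positive \cite{FI}, \cite{LR}, and it remains so for weakly superlinear semilinear equations \cite{FZ}. For uniformly parabolic quasilinear equations, local results are available, see \cite{LZ}. Linear equations degenerating at the boundary are treated in \cite{ACF}, \cite{CMV1} in one dimension, and in \cite{CMV2} in two dimensions when only the normal diffusion degenerates. Very recently, Yang, Gu and Zhou \cite{YGZ} handled the isotropic operator $\dv(x_2^\alpha\nabla)$, $0<\alpha<1$, on a square, by separation of variables.

Much less is known when the degeneracy comes from the solution itself. D\'iaz and Ramos \cite{DR} found an obstruction to approximate controllability for fast diffusion, and obtained a positive result when $\Phi$ is essentially linear at infinity. Coron, D\'iaz, Drici and Mingazzini \cite{CDDM} proved global null controllability in one dimension, with boundary controls and an additional force acting on the whole interval. The closest work with a localized force is that of Geshkovski \cite{Ge}. It is one-dimensional and local, around the Barenblatt solution, and the singular terms are removed from the nonlinearity. To our knowledge, exact controllability to nonzero trajectories was open for the true equation \eqref{eq1}--\eqref{eq3}, even locally.

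We prove that, if $\bar u$ fills $\Omega$ at some time $t_0<T$, then \emph{every} $u_0\in H^{-1}(\Omega)$ can be driven to $\bar u(T)$ (Theorem \ref{main}). There is no restriction on $m$, $n$, $\omega$ or $T-t_0$. For nonnegative nonzero data and large $T$, the state can be kept nonnegative (Corollary \ref{pos}).

The difference of two solutions which fill $\Omega$ satisfies a linear equation whose adjoint is
\begin{equation}\label{adj}
Py:=\rho(t,x)y_t+\Delta y=0\ \text{ in }(0,T)\times\Omega,\qquad y=0\ \text{ on }(0,T)\times\partial\Omega .
\end{equation}
Here $\rho$ is comparable to $d^{-\alpha}$, with $\alpha:=1-1/m\in(0,1)$. Since $\rho$ depends on the unknown control, one weight has to serve for a whole class of coefficients. We take it from Ait Ben Hassi, Ammar Khodja, Hajjaj and Maniar \cite{AAHM}. To couple two one-dimensional equations with different degeneracies, they replaced the usual profile $x^{2-\alpha}$ by $x^{2-\beta}$, $\alpha\le\beta<1$, and absorbed the new terms by a Hardy inequality. We use the profile $d^{2-\beta}$ with $\alpha<\beta<1$. The condition $\beta<1$ gives the convexity needed for tangential derivatives. The condition $\beta>\alpha$ makes the boundary layer, where the weight is ineffective, thin enough to be handled by Hardy's inequality
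\begin{equation}\label{hardy}
\int_\Omega d^{-2}z^2\,dx\le C\int_\Omega|\nabla z|^2\,dx,\qquad z\in H^1_0(\Omega).
\end{equation}
This yields local controllability. To make it global, we build large solutions which start from $0$, stay in a prescribed ball, and return close to $0$, in the spirit of Coron's return method \cite{Co}. They sweep any datum onto the boundary of the ball in an arbitrarily short time. We then enlarge the control region step by step, as Agrachev and Sarychev \cite{AS} do with sets of Fourier modes.

Section 2 recalls the well-posedness theory, and Section 3 contains the Carleman estimates. Observability and local controllability follow in Section 4, and the global results in Section 5. Two auxiliary lemmas are proved in the appendices.

\section{Well-posedness}
Let $H=H^{-1}(\Omega)$ and $G=(-\Delta)^{-1}:H\to H^1_0(\Omega)$. We endow $H$ with the scalar product $(u,z)_H=\langle u,Gz\rangle$. The function $\eta:=G1$ is comparable to $d$. We use the following known facts about the equation $u_t-\Delta\Phi(u)=f$.

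\begin{proposition}\label{wp}
(i) (\cite{Br}). The operator $-\Delta\Phi$, with the Dirichlet condition, is the subdifferential in $H$ of the densely defined convex functional $\frac1{m+1}\int_\Omega|u|^{m+1}$. For $u_0\in H$ and $f\in L^2(0,T;H)$ there is a unique solution $u\in C([0,T];H)$ with $\sqrt t\,\Phi(u)\in L^2(0,T;H^1_0)$. Two solutions satisfy
\begin{gather}
\frac12\frac{d}{dt}\|u-\tilde u\|_H^2+\int_\Omega(\Phi(u)-\Phi(\tilde u))(u-\tilde u)=(f-\tilde f,u-\tilde u)_H,\label{mono}\\
\|u(t)-\tilde u(t)\|_H\le\|u_0-\tilde u_0\|_H+\int_0^t\|f-\tilde f\|_H .\label{contr}
\end{gather}

(ii) (\cite{Va}). A bounded weak subsolution and a bounded weak supersolution which are ordered on the parabolic boundary of a smooth cylinder are ordered inside it.

(iii) (\cite{DB}). A weak solution in a cylinder, with $|u|,|f|\le M$, has at distance $\ge r$ from the parabolic boundary a modulus of continuity depending only on $n,m,M,r$.
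\end{proposition}

By (iii), uniformly bounded solutions with uniformly bounded sources which are close in $H$ are uniformly close away from the parabolic boundary. We denote by $S_t$ the semigroup corresponding to $f=0$. Comparison with the supersolutions $Ct^{-1/(m-1)}\eta^{1/m}$, $C$ large, and $(M_0+M\eta)^{1/m}$, $M_0\ge0$, gives
\begin{gather}
|\Phi(S_tu_0)|\le Ct^{-m/(m-1)}\eta\quad\text{for all }u_0\in H,\label{univ}\\
|\Phi(u_0)|\le M_0+M\eta,\ \ |f|\le M\quad\Longrightarrow\quad|\Phi(u)|\le M_0+M\eta .\label{bound}
\end{gather}
Let $\lambda_1$ and $\phi_1$ be the first Dirichlet eigenvalue and eigenfunction, with $0<\phi_1\le1$. For $0<c\le1$ the function $e^{-\lambda_1t}(c\phi_1)^{1/m}$ is a subsolution. Hence \eqref{fill} persists on $[t_0,T]$, with a constant depending only on $\Omega,m,c_0,T-t_0$. We shall also use the invariance of the equation under
\begin{equation}\label{scal}
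(u,f)\longmapsto\big(A\,u(A^{m-1}t,x),\ A^mf(A^{m-1}t,x)\big),\qquad A>0 .
\end{equation}

For the adjoint problem we introduce the space
\[
\Y:=\big\{y\in C([0,T];H^1_0(\Omega)):\ d^{\alpha/2}\Delta y,\ d^{-\alpha/2}y_t\in L^2((0,T)\times\Omega)\big\}.
\]

\begin{proposition}\label{lin}
For $y,\tilde y\in\Y$ one has
\begin{equation}\label{ibp}
\frac d{dt}\int_\Omega\nabla y\cdot\nabla\tilde y=-\int_\Omega(y_t\Delta\tilde y+\tilde y_t\Delta y).
\end{equation}
Let $\rho$ be measurable with $K^{-1}\le d^\alpha\rho\le K$. For each $y_T\in H^1_0(\Omega)$, problem \eqref{adj} has a unique solution $y\in\Y$ with $y(T)=y_T$. It satisfies $\|y\|_\Y\le C_K\|\nabla y_T\|_{L^2}$, and $\|\nabla y(t)\|_{L^2}$ is nondecreasing.
\end{proposition}
\begin{proof}
By \eqref{hardy}, $V=L^2(\Omega,d^\alpha dx)$ embeds continuously and densely in $H$. In terms of $z=-\Delta y$, the space $\Y$ is $\{z\in L^2(0,T;V):z_t\in L^2(0,T;V')\}$, with pivot space $H$. Problem \eqref{adj} is the backward problem for the coercive form $\int_\Omega\rho^{-1}z\tilde z$. All the assertions follow from Lions' theory \cite{LM}.
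\end{proof}

\section{Carleman estimates}
In this section $\rho$ is any measurable function, locally Lipschitz in $x$, such that
\begin{equation}\label{class}
K^{-1}\le d^\alpha\rho\le K,\qquad|\nabla(d^\alpha\rho)|\le Kd^{\gamma-1},
\end{equation}
where $K\ge1$ and $\gamma\in(0,1)$ are given. No regularity in $t$ is required, and all constants are uniform in this class. We set $a=1/\rho$. Double integrals are taken over $(0,T)\times\Omega$ unless otherwise indicated, and $\iint_{\omega_i}$ means over $(0,T)\times\omega_i$. We denote by $\Y_0$ the set of $y\in\Y$ which vanish for $t$ near $0$ and $T$.

Fix nonempty open sets $\omega_0\Subset\omega_1\Subset\omega_2\Subset\omega$. By \cite[Lemma 1.1]{FI} there is $\sigma\in C^\infty(\overline\Omega)$ with $0<\sigma\le1$ in $\Omega$, $\sigma=0$ on $\partial\Omega$, and $\nabla\sigma\ne0$ on $\overline\Omega\setminus\omega_0$. The quotient $\sigma/d$ is Lipschitz and bounded below. Fix
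\[
\beta\in(\alpha,1),\qquad k\ge4\quad\text{with}\quad(2-\beta)(1+1/k)\le2-\alpha .
\]
For parameters $\lambda,s\ge1$ we define
\begin{gather*}
\Theta(t)=\frac1{t^k(T-t)^k},\qquad\tau=s\Theta,\qquad F(r)=\int_0^r\xi^{1-\beta}e^{\lambda\xi}\,d\xi,\qquad D=4F(1),\\
\varphi=\tau\,(F(\sigma)-D),\qquad\mu=e^{-D\tau},\qquad N=\tau\sigma^{2-\beta}.
\end{gather*}

\begin{remark}
The following properties will be used repeatedly.
\begin{itemize}
\item Since $\frac12\sigma^{2-\beta}\le F(\sigma)\le e^\lambda\sigma^{2-\beta}$, we have
\begin{equation}\label{w1}
\mu^2e^{N}\le e^{2\varphi}\le\mu^2\exp(2e^\lambda N),\qquad e^{2\varphi}\le\mu^{3/2}.
\end{equation}
\item From $|\Theta'|\le kT\Theta^{1+1/k}$, the choice of $k$, and $\tau\ge N$, we get
\begin{equation}\label{w2}
\sigma^{2-\alpha}|\tau'|\le Cs^{-1/k}N^{1+1/k},\qquad\sigma^{2-\alpha}|\tau'|/\tau\le C(N/s)^{1/k}.
\end{equation}
This is where $\beta>\alpha$ is needed.
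\item The function $N$ is the effective large parameter. We treat separately the regions where it is large and where it is bounded.
\end{itemize}
\end{remark}

\begin{theorem}\label{inner}
There exist $\lambda\ge1$, $\Lambda_1\ge2$ and $C$ such that, for all $s\ge1$ and all $y\in\Y_0$ vanishing on $\{N<\Lambda_1\}$ and on $(0,T)\times\omega_0$,
\[
\iint\big(\sigma^{\alpha-2}N|\nabla y|^2+\sigma^{\alpha-4}N^3y^2\big)e^{2\varphi}\le C\iint\sigma^\alpha|Py|^2e^{2\varphi}.
\]
\end{theorem}
\begin{proof}
The function $z=e^\varphi y$ has compact support, and $z_t,\nabla^2z\in L^2$. Put
\begin{gather*}
\ell=\tau F'(\sigma),\qquad g=\frac{F''(\sigma)}{F'(\sigma)}=\frac{1-\beta}\sigma+\lambda,\qquad q=|\nabla\varphi|^2=\ell^2|\nabla\sigma|^2,\\
X=a\nabla\varphi=a\ell\nabla\sigma,\qquad b=a\ell\Big(2g+\frac\alpha\sigma\Big)|\nabla\sigma|^2 .
\end{gather*}
Then $e^\varphi Py=L^+z+\rho L^-z+Ez$, where
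\[
L^+z=\Delta z+qz,\qquad L^-z=z_t-2X\cdot\nabla z-bz,\qquad E=\rho b-\Delta\varphi-\rho\varphi_t .
\]
Since $4L^+z\,L^-z\le a(L^+z+\rho L^-z)^2$, we have
\begin{equation}\label{c1}
2\iint L^+z\,L^-z\le\iint a|Py|^2e^{2\varphi}+\iint aE^2z^2 .
\end{equation}
Integration by parts gives
\begin{align}\label{c2}
\iint L^+z\,L^-z={}&\iint\Big[2\sum_{i,j}\partial_iX_j\,\partial_iz\,\partial_jz+(b-\dv X)(|\nabla z|^2-qz^2)+(X\cdot\nabla q)z^2\Big]\notag\\
&+\iint\Big[z\nabla b\cdot\nabla z-\frac12q_tz^2\Big].
\end{align}
By \eqref{class}, $\nabla\log a=\alpha\nabla\sigma/\sigma+O(\sigma^{\gamma-1})$. Hence, with implicit constants independent of $\lambda$ and $s$,
\begin{align*}
\partial_iX_j&=a\ell\big[(g+\alpha/\sigma)\,\partial_i\sigma\,\partial_j\sigma+O(\sigma^{\gamma-1})\big],\\
b-\dv X&=a\ell\big[g|\nabla\sigma|^2+O(\sigma^{\gamma-1})\big],\\
X\cdot\nabla q&=a\ell^3\big[2g|\nabla\sigma|^4+O(1)\big].
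\end{align*}
Young's inequality gives $1\le\sigma^{\gamma-1}\le\lambda^{-\gamma}g/(1-\beta)$, and $|\nabla\sigma|$ is bounded below on the support of $z$. So we can fix $\lambda$ so large that the first bracket in \eqref{c2} is at least $c\,a\ell g(|\nabla z|^2+\ell^2z^2)$.

Now $a$, $\ell$, $g$ are comparable to $\sigma^\alpha$, $N/\sigma$, $1/\sigma$ respectively. The first bracket is therefore at least $cJ$, where
\[
J=\sigma^{\alpha-2}N|\nabla z|^2+\sigma^{\alpha-4}N^3z^2 .
\]
On $\{N\ge1\}$ we deduce from \eqref{class} and \eqref{w2} that
\[
|\nabla b|\le C\sigma^{\alpha-3}N,\qquad|q_t|\le C\sigma^{\alpha-4}N^{2+1/k},\qquad aE^2\le C\sigma^{\alpha-4}N^{2+2/k}.
\]
As $k\ge4$, the second bracket in \eqref{c2} and the term $aE^2z^2$ are bounded by $CN^{-1/2}J$. For $\Lambda_1$ large they are absorbed, and \eqref{c1} yields $\iint J\le C\iint a|Py|^2e^{2\varphi}$. We return to $y$ by means of $e^\varphi|\nabla y|\le|\nabla z|+CN|z|/\sigma$.
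\end{proof}

From now on $\lambda$ and $\Lambda_1$ are fixed. We turn to the boundary layer.

\begin{lemma}\label{layer}
Let $\Lambda\ge1$ and $\delta(t)=(2\Lambda/\tau(t))^{1/(2-\beta)}$. There is $s_0(\Lambda)$ such that, for $s\ge s_0(\Lambda)$ and all $y\in\Y_0$ vanishing on $\{N>2\Lambda\}$,
\[
\iint\delta^{\alpha-2}\big(|\nabla y|^2+\sigma^{-2}y^2\big)\mu^2\le C\iint\sigma^\alpha|Py|^2\mu^2,
\]
with $C$ independent of $\Lambda$ and $s$.
\end{lemma}
\begin{proof}
Let $z=\mu y$. It is supported in $\{\sigma\le\delta\}$, so \eqref{hardy} gives $\int_\Omega\rho z^2\le C\delta^{2-\alpha}\int_\Omega|\nabla z|^2$. Also $\int_\Omega|\nabla z|^2\le(\int_\Omega\rho z^2)^{1/2}(\int_\Omega a|\Delta z|^2)^{1/2}$. Consequently
\begin{equation}\label{l1}
\delta^{2\alpha-4}\int_\Omega\rho z^2+\delta^{\alpha-2}\int_\Omega\big(|\nabla z|^2+\sigma^{-2}z^2\big)\le C\int_\Omega a|\Delta z|^2 .
\end{equation}
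We have $Pz=\mu Py-D\tau'\rho z$, and $\iint z_t\Delta z=0$ by \eqref{ibp}. Thus
\[
\iint a|\Delta z|^2\le\iint a|Pz|^2\le2\iint a|Py|^2\mu^2+2D^2\iint|\tau'|^2\rho z^2 .
\]
For $s$ large, $\delta\le1$ and, as in \eqref{w2}, $\delta^{2-\alpha}|\tau'|\le Cs^{-1/k}\Lambda^{1+1/k}$. By \eqref{l1}, the last integral is absorbed when $s\ge s_0(\Lambda)$, and the lemma follows.
\end{proof}

\begin{theorem}\label{carl}
There exist $C$ and $s_0$ such that, for all $s\ge s_0$ and all $y\in\Y$,
\begin{equation}\label{carleq}
\iint|\nabla y|^2e^{2\varphi}\le C\Big(\iint d^\alpha|Py|^2e^{2\varphi}+\iint_{\omega_1}\big(|\nabla y|^2+y^2\big)e^{2\varphi}\Big).
\end{equation}
\end{theorem}
\begin{proof}
By \eqref{w1} the weight vanishes to infinite order at $t=0$ and $t=T$. A cut-off in time therefore reduces the proof to $y\in\Y_0$. Let $\mathcal R$ be the parenthesis in \eqref{carleq}, let $\Lambda_2\ge2\Lambda_1$, and set
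\[
\mathcal E=\sigma^{\alpha-2}|\nabla y|^2+\sigma^{\alpha-4}y^2,\qquad I_i=\iint_{\{\Lambda_i\le N\le2\Lambda_i\}}\mathcal E\mu^2,\quad i=1,2 .
\]
These integrals are finite. Below, $s$ is large depending on $\Lambda_2$, and $C$ depends on neither.

Take a smooth $\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put $\chi_i=\chi(N/\Lambda_i)$. For $s\ge\Lambda_2$, \eqref{w2} gives
\[
\sigma|\nabla\chi_i|+\sigma^2|\Delta\chi_i|+\sigma^2\rho|\partial_t\chi_i|\le C .
\]
Hence $\sigma^\alpha|P(\chi_iy)-\chi_iPy|^2\le C\mathcal E\,1_{\{\Lambda_i\le N\le2\Lambda_i\}}$. Let $\xi(x)$ be smooth, equal to $0$ on $\omega_0$ and to $1$ outside $\omega_1$. We apply Theorem \ref{inner} to $\xi\chi_1y$, and Lemma \ref{layer} with $\Lambda=\Lambda_2$ to $(1-\chi_2)y$. In view of \eqref{w1}, this gives
\begin{align}
\iint_{\{N\ge2\Lambda_1\}}\mathcal Ee^{2\varphi}&\le C(I_1+\mathcal R),\label{g1}\\
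\iint_{\{N\le\Lambda_2\}}\delta^{\alpha-2}\big(|\nabla y|^2+\sigma^{-2}y^2\big)\mu^2&\le C(I_2+\mathcal R).\label{g2}
\end{align}
The left side of \eqref{g1} is at least $e^{\Lambda_2}I_2$. Since $\delta\le\Lambda_2\sigma$ where $N\ge\Lambda_1$, the left side of \eqref{g2} is at least $\Lambda_2^{-2}I_1$. So $e^{\Lambda_2}I_2\le C\Lambda_2^2(I_2+\mathcal R)$. We now fix $\Lambda_2$ large and obtain $I_1+I_2\le C\mathcal R$. On $\{N\le\Lambda_2\}$ the weights $\mu^2$ and $e^{2\varphi}$ are comparable, so adding \eqref{g1} and \eqref{g2} gives \eqref{carleq}.
\end{proof}

\section{Observability and local exact controllability}
We fix $s=s_0$.

\begin{theorem}\label{obs}
Assume \eqref{class}. Every solution $y\in\Y$ of \eqref{adj} satisfies
\[
\int_\Omega|\nabla y(0)|^2+\big\|\mu^{4/3}y\big\|_{L^\infty((0,T)\times\omega_2)}^2\le C\iint_{\omega_2}\mu^{4/3}y^2 .
\]
\end{theorem}
\begin{proof}
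Near $\overline{\omega_2}$ the equation $y_t+\dv(a\nabla y)-\nabla a\cdot\nabla y=0$ is uniformly backward parabolic with bounded coefficients. Multiply it by $\zeta^2\mu^{3/2}y$, where $\zeta\in C_c^\infty(\omega_2)$ equals $1$ on $\omega_1$. Since $|(\mu^{3/2})'|\le C\mu^{4/3}$, we get the Caccioppoli inequality
\[
\iint_{\omega_1}\mu^{3/2}|\nabla y|^2\le C\iint_{\omega_2}\mu^{4/3}y^2 .
\]
Together with \eqref{carleq}, \eqref{w1} and Poincar\'e's inequality, this yields
\begin{equation}\label{o1}
\iint\mu^2\big(|\nabla y|^2+y^2\big)\le C\iint_{\omega_2}\mu^{4/3}y^2 .
\end{equation}
The bound on $\nabla y(0)$ follows, because $\|\nabla y(t)\|_{L^2}$ is nondecreasing.

Next let $r^2=c\,t(T-t)$. For $c$ small we have $\mu\ge\mu(t)^{7/6}$ on $(t,t+r^2)$. The local boundedness estimate \cite[Ch.~III]{LSU} on $(t,t+r^2)\times B(x,r)$ gives, for $x\in\omega_2$,
\[
|y(t,x)|\le Cr^{-(n+2)/2}\mu(t)^{-7/6}\|\mu y\|_{L^2((0,T)\times\Omega)} .
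\]
As $r^{-(n+2)/2}\mu^{1/6}$ is bounded, \eqref{o1} gives the second bound.
\end{proof}

The next lemma, proved in Appendix 1, keeps the nonlinear problem inside the class \eqref{class}.

\begin{lemma}\label{apriori}
Let the trajectory $\bar u$ satisfy \eqref{fill} with $t_0=0$. There exist $\eps_0,\gamma\in(0,1)$ and $K$, depending only on $\Omega,\omega_2,m,T,c_0$, with the following property. If $\|u_0-\bar u(0)\|_H\le\eps_0$, $|h|\le\eps_0$, and $h=0$ outside $(T/2,T)\times\omega_2$, then $v=\Phi(u)$ satisfies
\[
K^{-1}\le v/d\le K,\qquad|\nabla(v/d)|\le Kd^{\gamma-1}\qquad\text{in }[T/2,T]\times\Omega .
\]
\end{lemma}

\begin{theorem}\label{local}
Let the trajectory $\bar u$ satisfy \eqref{fill} with $t_0=0$. There is $\eps_*>0$, depending only on $\Omega,\omega,m,T,c_0$, such that every $u_0$ with $\|u_0-\bar u(0)\|_H\le\eps_*$ can be driven to $\bar u(T)$ at time $T$. If $u_0\ge0$, the controlled solution is nonnegative.
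\end{theorem}
\begin{proof}
We use the classical scheme of penalized duality and fixed point, as in \cite{Ba}, \cite{FZ}. Proposition \ref{lin} and Theorem \ref{obs} are applied on the interval $(T/2,T)$. Let $Q_2=(T/2,T)\times\omega_2$, and let $\mathcal K$ be the set of controls allowed in Lemma \ref{apriori}. It is convex, and it is compact and metrizable for the weak topology of $L^2(Q_2)$.

For $h\in\mathcal K$, let $u_h$ be the solution of \eqref{eq1}--\eqref{eq3}, and put
\[
w=u_h-\bar u,\qquad\rho_h=\frac1m\int_0^1\big(\theta\Phi(u_h)+(1-\theta)\Phi(\bar u)\big)^{-\alpha}d\theta .
\]
By Lemma \ref{apriori}, applied to $u_h$ and to $\bar u$, the coefficient $\rho_h$ satisfies \eqref{class} with constants independent of $h$. The state $w_0=w(T/2)$ does not depend on $h$, and $\|w_0\|_H\le\eps_*$. We have $w_t-\Delta(w/\rho_h)=h$ and $Gw\in\Y$. So \eqref{ibp} gives, for each solution $\tilde y$ of \eqref{adj} with $\rho=\rho_h$,
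\begin{equation}\label{dual}
\langle w(T),\tilde y_T\rangle=\langle w_0,\tilde y(T/2)\rangle+\iint_{Q_2}h\tilde y .
\end{equation}

Fix $\eps>0$. By the Lax--Milgram theorem there is a unique solution $y$ of \eqref{adj} such that, for all solutions $\tilde y$,
\begin{equation}\label{EL}
\iint_{Q_2}\mu^{4/3}y\tilde y+\eps\int_\Omega\nabla y_T\cdot\nabla\tilde y_T+\langle w_0,\tilde y(T/2)\rangle=0 .
\end{equation}
Define $\Gamma(h)=\mu^{4/3}y1_{Q_2}$. Taking $\tilde y=y$ and using Theorem \ref{obs}, we find
\[
\|\Gamma(h)\|_{L^\infty}+\sqrt\eps\,\|\nabla y_T\|_{L^2}\le C\eps_* .
\]
Thus $\Gamma$ maps $\mathcal K$ into itself if $\eps_*$ is small, independently of $\eps$.

Let us check that $\Gamma$ is continuous. Suppose $h_j\rightharpoonup h$. By Proposition \ref{wp}(iii), the functions $u_{h_j}$ are relatively compact in $L^2((T/2,T)\times\Omega)$. Then \eqref{mono} shows that $u_{h_j}(t)\to u_h(t)$ in $H$, so $\rho_{h_j}\to\rho_h$ pointwise. For a fixed $\tilde y_T$, the corresponding solutions $\tilde y_j$ converge to $\tilde y$ in $C([T/2,T];H^1_0)$, by \eqref{ibp} and dominated convergence. The solutions $y_j$ of \eqref{EL} are bounded in $\Y$, and each of their weak limits satisfies \eqref{adj} and \eqref{EL} for $\rho_h$. By uniqueness, $\Gamma(h_j)\rightharpoonup\Gamma(h)$.

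The Schauder--Tychonoff theorem gives a fixed point $h_\eps$. For it, \eqref{dual} and \eqref{EL} imply $\|w(T)\|_H=\eps\|\nabla y_T\|_{L^2}\le C\sqrt\eps$. A weak limit $h$ of $h_\eps$ as $\eps\to0$ then satisfies $u_h(T)=\bar u(T)$. If $u_0\ge0$, then $u_h\ge0$ on $[0,T/2]$ by comparison, and on $[T/2,T]$ by Lemma \ref{apriori}.
\end{proof}

\section{Approximate and global exact controllability}
For $u_0,u_1\in H$ we write $u_0\leadsto_\omega u_1$, or simply $u_0\leadsto u_1$, if for every $\eps>0$ there are a time $t<\eps$ and a control in $\omega$ whose solution satisfies $\|u(t)-u_1\|_H<\eps$. By \eqref{contr}, this relation is transitive and closed in $H\times H$. Moreover,
\begin{equation}\label{kick}
u_0\leadsto u_0+g\qquad\text{for all }u_0\in H,\ g\in C_c^\infty(\omega).
\end{equation}
Indeed, by density we may assume $u_0\in C_c^\infty(\Omega)$. On $(0,\eps)$ the function $u_0+tg/\eps$ solves the equation with a source which differs from $g/\eps$ by $O(1)$ in $H$, and \eqref{contr} applies. The following lemma is proved in Appendix 2.

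\begin{lemma}\label{weak}
If $y_j\rightharpoonup y$ in $H$, then $S_ty_j\to S_ty$ in $H$ for each $t>0$. Consequently, $u_0\leadsto y$ whenever $y$ is a weak limit of states reached from $u_0$ at times tending to $0$, and the set $\{y:u_0\leadsto y\}$ is weakly sequentially closed.
\end{lemma}

In the next three statements all the balls $B_r$ have the same centre, a point of $\omega$ which we take as the origin. We first build the oscillating solutions. It is essential that $M$ below does not depend on $\eps$.

\begin{lemma}\label{pulse}
Let $0<R<R'$ with $B_{R'}\Subset\Omega$. There is $M$ such that, for every $\eps>0$, one can find $L\ge4$ and a control $h$ on $(0,L)\times\omega$, with $|h|\le M$, whose solution $U$ with $U(0)=0$ satisfies:
\begin{itemize}
\item[(a)] $U(t,x)=0$ for $|x|\ge R'$ and $0\le t\le L$;
\item[(b)] for each $x\in B_R$ there is $t\in[1,L]$ such that $|U(t,x)|\ge1$;
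\item[(c)] $\|U(L)\|_{L^\infty}\le\eps L^{-1/(m-1)}$.
\end{itemize}
\end{lemma}
\begin{proof}
We solve the Dirichlet problem in $B_{2R'}$ instead of $\Omega$. Once (a) is proved, $U$ is also a solution in $\Omega$. Fix $r<R$ with $B_r\subset\omega$, and a nonzero radial function $0\le\chi\in C_c^\infty(B_{r/2})$.

Let $\theta=8^{-1/(m-1)}$. By Proposition \ref{wp}(iii) there is $\kappa_0>0$ such that any solution without source in a cylinder $(-\infty,t_1]\times B_1$, with $|u|\le1$, satisfies
\begin{equation}\label{sample}
|u(t,0)-u(t',0)|\le\theta\quad\text{if }|t-t'|\le\kappa_0 .
\end{equation}
Put $\kappa=\kappa_0(R'-R)^2/4$. For $L$ large, the interval $(2,L/2)$ contains $I=\lfloor(4L-16)/\kappa\rfloor$ disjoint intervals of length $\kappa/8$. For $p\in\R^I$, let $U_p$ be the solution with zero datum whose source is $p_i\chi$ on the $i$-th interval and $0$ at other times. We extend it by $0$ to $t<0$. It is radial, and we write $U_p(t,\varrho)$ for its value at $|x|=\varrho$. The map $p\mapsto U_p$ is odd. By Proposition \ref{wp} and \eqref{bound}, it is continuous for locally uniform convergence. Hence
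\[
\mathcal O=\Big\{p\in\R^I:\max_{t\le L}|U_p(t,R)|<1\Big\}
\]
is an open symmetric neighbourhood of $0$.

\emph{Step 1: $\max_i|p_i|$ is bounded on $\mathcal O$, uniformly in $L$.} Let $A=\max_i|p_i|>0$. By oddness we may assume $A=p_j$ for some $j$. Let $t_j$ be the left end of the $j$-th interval, and set $V(t)=A^{-1/m}U_p(t_j+A^{-\alpha}t)$. By \eqref{bound}, $V$ is bounded independently of $p$ and $L$. By \eqref{scal}, it solves the equation with source $\chi$ on $(0,A^\alpha\kappa/8)$.

That equation has the stationary solution $V_\infty=(G\chi)^{1/m}>0$. From \eqref{mono},
\[
\frac d{dt}\|V-V_\infty\|_H^2\le-c\int|V-V_\infty|^{m+1}\le-c'\|V-V_\infty\|_H^{m+1},
\]
so $\|V(t)-V_\infty\|_H\le Ct^{-1/(m-1)}$. If $A$ is large, equicontinuity gives $V(A^\alpha\kappa/8,R)\ge V_\infty(R)/2$. For $p\in\mathcal O$ this forces $A^{1/m}V_\infty(R)\le2$.

\emph{Step 2: choice of $p$.} Let $R_l=R'-2^{-l}(R'-R)$ for $l\ge0$. We impose
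\begin{equation}\label{cond1}
U_p(i2^l\kappa,R_{l+1})=0\qquad\text{for }l\ge0,\ 1\le i\le L/(2^l\kappa).
\end{equation}
These are at most $2L/\kappa$ conditions.

The function $L^{1/(m-1)}U_p(Lt)$ is a trajectory for $1/2\le t\le1$. By \eqref{univ} and Proposition \ref{wp}(iii), $L^{1/(m-1)}U_p(L)$ has on $\overline{B_{R'}}$ a modulus of continuity independent of $p$ and $L$. So there is a finite set $Z_\eps\subset[0,R']$, independent of $p$ and $L$, such that
\begin{equation}\label{cond2}
U_p(L,\varrho)=0\qquad\text{for }\varrho\in Z_\eps
\end{equation}
implies $|U_p(L)|\le\eps L^{-1/(m-1)}$ in $B_{R'}$.

Take $L$ so large that $I>2L/\kappa+\#Z_\eps$. The Borsuk--Ulam theorem \cite[\S4]{De} states that an odd continuous map from the boundary of a bounded symmetric open neighbourhood of $0$ in $\R^I$ to a space of smaller dimension has a zero. Thus some $p\in\partial\mathcal O$ satisfies \eqref{cond1} and \eqref{cond2}. We set $U=U_p$, so that $\max_t|U(t,R)|=1$.

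\emph{Step 3: verification.} We claim that $|U|\le\theta^l$ for $|x|\ge R_l$. For $l=0$ this follows by comparison with constants. Assume it for some $l$, and let $|x|=R_{l+1}$ and $\ell=R_{l+1}-R_l$. The function
\[
(t,x')\longmapsto\theta^{-l}U(8^l\ell^2t,\,x+\ell x')
\]
is a solution without source for $|x'|<1$, and it is bounded by $1$. Since $8^l\ell^2\kappa_0=2^l\kappa$, we deduce from \eqref{sample}, \eqref{cond1} and $U(0)=0$ that $|U(t,R_{l+1})|\le\theta^{l+1}$ for all $t\le L$. Comparison extends this bound to $|x|\ge R_{l+1}$. The claim gives (a), and then (c) follows from \eqref{cond2}.

For $r/2\le\varrho\le R$, comparison in $\{|x|>\varrho\}$ gives $\max_t|U(t,\varrho)|\ge\max_t|U(t,R)|=1$. This is (b) for $|x|\ge r/2$. Finally, $U=0$ for $t\le2$. On this time interval we replace it by $\zeta^2$, where $\zeta\in C_c^\infty((0,2)\times B_r)$ and $\zeta(1,\cdot)=1$ on $B_{r/2}$. This only requires a fixed bounded control in $B_r$, and it completes (b).
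\end{proof}

Let $H_R$ be the closed subspace of the elements of $H$ which vanish in $B_R$. It is the closure of $C_c^\infty(\Omega\setminus\overline{B_R})$, since both spaces have the annihilator $H^1_0(B_R)$. Let $\Pi_R$ be the orthogonal projection onto $H_R$. This is the classical balayage onto $\partial B_R$:
\begin{equation}\label{bal}
\langle\Pi_Ru,\zeta\rangle=\langle u,\zeta_R\rangle,\qquad\zeta\in H^1_0(\Omega),
\end{equation}
where $\zeta_R\in H^1_0(\Omega)$ is harmonic in $B_R$ and equals $\zeta$ outside.

\begin{proposition}\label{sweep}
If $B_R\Subset\Omega$, then $u_0\leadsto\Pi_Ru_0$ for all $u_0\in H$.
\end{proposition}
\begin{proof}
By density we may assume $|u_0|\le M_0$. Fix $R'>R$ with $B_{R'}\Subset\Omega$. For a large integer $J$, take $h,U,L$ from Lemma \ref{pulse} with $\eps=J^{-2-2/(m-1)}$, and put $\delta=(J^2L)^{-1/(m-1)}$. Then
\begin{equation}\label{par}
\|U(L)\|_{L^\infty}\le\delta J^{-2},\qquad JL\,\delta^{m-1}=1/J .
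\end{equation}
Extend $h$ and $U$ periodically from $[0,L)$ to $[0,JL]$, so that $U$ jumps back to $0$ at the end of each period. Let $u,u^0,u^\pm$ be the solutions with control $h$ and data $\delta u_0$, $0$, $\pm\delta M_0$. The constants below do not depend on $J$.

\emph{Step 1: outside $B_{R'}$.} Let $z\in C_c^\infty(\Omega\setminus\overline{B_{R'}})$. By (a), $U$ and $z$ have disjoint supports. So on each period $U+\delta z$ solves the equation with source $h-\delta^m\Delta\Phi(z)$. We apply \eqref{contr} on each period and add up the jumps of $U$. With \eqref{par} we obtain
\begin{equation}\label{s1}
\|u(t)-U(t)-\delta z\|_H\le\delta\big(\|u_0-z\|_H+C_z/J\big),\qquad0\le t\le JL .
\end{equation}
In the same way,
\begin{equation}\label{s2}
\|u^0(t)-U(t)\|_H\le C\delta/J,\qquad\|u^\pm(t)-U(t)\|_H\le C\delta .
\end{equation}

\emph{Step 2: inside $B_R$.} Put $w=u^+-u^-\ge0$ and $q=\Phi(u^+)-\Phi(u^-)\ge0$. Then $w_t=\Delta q$, that is, $\partial_tGw=-q$. As $Gw\ge0$, we get $\int_0^{JL}\!\int_\Omega q\le C\delta$. Hence some period $\mathcal P=[(j-1)L,jL]$ satisfies
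\begin{equation}\label{s3}
\int_{\mathcal P}\int_\Omega q\le C\delta/J .
\end{equation}

By \eqref{bound}, the functions $u^\pm$ and $U$ are bounded independently of $J$. We use Proposition \ref{wp}(iii), property (b), \eqref{s2} and $\delta\to0$. They give $\varrho>0$, independent of $J$, such that the following holds for $J$ large. For each $x\in B_R$ there is an interval $\mathcal I\subset\mathcal P$ of length $\varrho$ such that, on $\mathcal I\times B(x,\varrho)$, the functions $u^\pm$ are both $\ge1/2$ or both $\le-1/2$. On this set $w\le2^{m-1}q$.

Let $0\le\zeta\in C_c^\infty(B(x,\varrho))$. By \eqref{s3}, the mean value of $\int w(t)\zeta$ over $\mathcal I$ is at most $C_\zeta\delta/J$. So is its oscillation over $\mathcal P$, because its derivative is $\int q\Delta\zeta$. Therefore $\int w(jL)\zeta\le C_\zeta\delta/J$. By comparison $|u-u^0|\le w$, and $U(jL)=0$. With \eqref{s2}, we conclude that $y_J:=u(jL)/\delta$ tends to $0$ in $\mathcal D'(B_R)$.

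\emph{Step 3: passage to the limit.} By \eqref{scal} and \eqref{par}, $y_J$ is reached from $u_0$ at a time at most $1/J$. By \eqref{s1} the sequence $(y_J)$ is bounded in $H$. Let $y$ be a weak limit point. Lemma \ref{weak} and the two previous steps give
\[
u_0\leadsto y,\qquad y\in H_R,\qquad\|y-z\|_H\le\|u_0-z\|_H\quad\text{for }z\in C_c^\infty(\Omega\setminus\overline{B_{R'}}).
\]
Let $R'\downarrow R$ and take a second weak limit. We obtain $y$ with the same properties, the inequality now holding for all $z\in H_R$. It says that the linear form $(u_0-y,\cdot)_H$ is bounded above on $H_R$. This form is thus zero on $H_R$, and $y=\Pi_Ru_0$.
\end{proof}

\begin{corollary}\label{print}
If $B_R\Subset\Omega$, then $u_0\leadsto u_0+g$ for all $u_0\in H$ and $g\in C_c^\infty(B_R)$.
\end{corollary}
\begin{proof}
Let $R\ge r_1>\dots>r_l>0$ and $g_1,\dots,g_l\in C_c^\infty(\omega)$. The projection $\Pi_r$ is the identity on $H_{r'}$ when $r'\ge r$. Using Proposition \ref{sweep} and \eqref{kick} alternately, we get
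\[
u_0\leadsto\Pi_Ru_0\leadsto\Pi_Ru_0+g_1\leadsto\Pi_Ru_0+\Pi_{r_1}g_1\leadsto\dots\leadsto\Pi_Ru_0+\sum_{i=1}^l\Pi_{r_i}g_i .
\]
These sums form a vector space, and it suffices to show that its closure contains $u_0-\Pi_Ru_0+g$.

Let $\zeta\in H^1_0(\Omega)$ annihilate this space. By \eqref{bal}, for each $r\le R$ the function $\zeta_r$ vanishes in $\omega$. Being harmonic in $B_r$, it vanishes in all of $B_r$. So the trace of $\zeta$ on $\partial B_r$ is zero for every $r\le R$. Hence $\zeta=0$ in $B_R$ and $\zeta_R=\zeta$. Then $\langle u_0-\Pi_Ru_0+g,\zeta\rangle=0$, and the Hahn--Banach theorem concludes.
\end{proof}

\begin{theorem}\label{approx}
For all $T,\eps>0$ and $u_0,u_1\in H^{-1}(\Omega)$, there is a control such that the solution of \eqref{eq1}--\eqref{eq3} satisfies $\|u(T)-u_1\|_H<\eps$.
\end{theorem}
\begin{proof}
Call an open set $O\subset\Omega$ \emph{active} if $y\leadsto_\omega y+g$ for all $y\in H$ and $g\in C_c^\infty(O)$. By \eqref{kick}, $\omega$ is active. By a partition of unity, a union of active sets is active. Let $O$ be the largest active set.

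We claim that $y\leadsto_Oy'$ implies $y\leadsto_\omega y'$. By \eqref{contr}, it is enough to consider controls in $O$ which are step functions of time with values in $C_c^\infty(O)$. Suppose the control equals $g$ during a time $t$. We use Trotter's formula for two subdifferentials \cite{KM}, one of the two functionals being linear here. It states that the final state is the limit in $H$, as $l\to\infty$, of the $l$-th iterate of the map
\[
y\longmapsto S_{t/l}\big(y+tg/l\big).
\]
Each translation can be performed from $\omega$ with arbitrarily small error and duration. By \eqref{contr} the errors at most add up, and the claim follows.

Corollary \ref{print}, applied with $O$ in place of $\omega$, now shows that every ball $B\Subset\Omega$ centred in $O$ is active. So $O$ is relatively closed in $\Omega$, and $O=\Omega$. By density, $y\leadsto_\omega y'$ for all $y,y'\in H$.

In particular, some control of duration $t<T$ brings $S_Tu_0$ within $\eps/2$ of $u_1$, with $t$ so small that $\|S_{T-t}u_0-S_Tu_0\|_H<\eps/2$. We apply it on $(T-t,T)$ and take $h=0$ before.
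\end{proof}

We can now state the main result.

\begin{theorem}\label{main}
Let $m>1$, $n\ge1$, $T>0$, and let $\omega$ be any nonempty open subset of $\Omega$. Let $\bar u$ be a trajectory which fills $\Omega$ at some time $t_0\in[0,T)$. Then, for every $u_0\in H^{-1}(\Omega)$, there exists $h\in L^\infty((0,T)\times\omega)$ such that the solution of \eqref{eq1}--\eqref{eq3} satisfies $u(T)=\bar u(T)$.
\end{theorem}
\begin{proof}
Since \eqref{fill} persists, we may assume $t_0>0$. Let $\eps_*$ be given by Theorem \ref{local} on $[t_0,T]$. Theorem \ref{approx} provides a control on $(0,t_0)$ with $\|u(t_0)-\bar u(t_0)\|_H\le\eps_*$. Theorem \ref{local} then provides the control on $(t_0,T)$.
\end{proof}

\begin{corollary}\label{pos}
Let $u_0$ and $\bar u(0)$ be bounded, nonnegative and nonzero. For every sufficiently large $T$ there is a control such that $u(T)=\bar u(T)$ and $u\ge0$.
\end{corollary}
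\begin{proof}
By \cite{AP} and \cite[Ch.~20]{Va}, there is a function $W$, with $W^m$ comparable to $d$, such that $t^{1/(m-1)}S_ty/W\to1$ uniformly in $\Omega$ as $t\to\infty$, for every bounded, nonnegative and nonzero $y$. Apply \eqref{scal} with $A^{m-1}=T/2$ to $S_tu_0$ and to $\bar u$. For $T$ large, the two rescaled trajectories satisfy \eqref{fill} at time $1$ with a fixed $c_0$, and their distance in $H$ at that time tends to $0$. We apply Theorem \ref{local} on $[1,2]$ and scale back.
\end{proof}

\begin{remark}
Two features of these statements cannot be removed.
\begin{itemize}
\item In short time the state must in general change sign. Let $M=\|\bar u(0)\|_{L^\infty}$, and let $u_0\ge M+1$ on a ball $B\Subset\Omega\setminus\overline\omega$. A nonnegative controlled solution lies above the trajectory in $B$ with datum $M+1$. For small $T$ it therefore exceeds $M\ge\sup\bar u(T)$ somewhere.
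\item For $n\ge2$ there is no analogue in $\R^n$ for compactly supported trajectories, such as Barenblatt's, even locally. As in Hele-Shaw flows \cite{Ri}, $\frac d{dt}\int up=\int_\omega hp$ for every harmonic polynomial $p$. If $\omega\subset B_r$, the equality $u(T)=\bar u(T)$ thus forces $\int(u_0-\bar u(0))(x_1+ix_2)^l\,dx=O(r^l)$ as $l\to\infty$. By the mean value property, this fails when $u_0-\bar u(0)$ is a nonzero nonnegative bump, radial about $(2r,0,\dots,0)$, however small.
\end{itemize}
\end{remark}

\section{Appendix 1}
We prove Lemma \ref{apriori}. Much finer boundary regularity is known for uncontrolled solutions \cite{JRX}. We need uniformity in the control and in data of either sign, so we give a direct proof. Step 2 adapts Krylov's boundary argument \cite{Kr}.

\begin{proof}[Proof of Lemma \ref{apriori}]
\emph{Step 1: two-sided bounds.} By \eqref{univ} and \eqref{bound}, $|v|$ and $\Phi(\bar u)$ are at most $Cd$ for $t\ge T/16$. Also $\Phi(\bar u)\ge c_1d$ on $[0,T]$. Then \eqref{contr} and Proposition \ref{wp}(iii) give
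\begin{equation}\label{a1}
v\ge c_1d-\eps_1\quad\text{in }[T/8,T]\times\Omega,\qquad\text{where }\eps_1\to0\text{ as }\eps_0\to0 .
\end{equation}
Let $f(\xi)=\xi+|\xi|^{2-\alpha}$. Choose $d_0$ so small that $d$ is smooth on the closure of the collar $\Omega_0=\{d<d_0\}$, that this closure does not meet $\overline{\omega_2}$, and that
\[
\tfrac12\le f'(\xi)\le2,\qquad f''(\xi)+f'(\xi)\Delta d\ge c|\xi|^{-\alpha}\quad\text{in }\Omega_0,\ \text{ for }0<|\xi|\le d_0 .
\]
Set $\underline v=\frac{c_1}4f(\xi)$, where $\xi=d-\nu(T/4-t)_+$ and $\nu=64\eps_1/(c_1T)$. For $\eps_1$ small,
\[
\partial_t\Phi^{-1}(\underline v)\le C\nu|\xi|^{-\alpha}\le\Delta\underline v\qquad\text{in }(T/8,T)\times\Omega_0 .
\]
As $f'$ and $\Phi^{-1}\circ f$ are absolutely continuous, $\Phi^{-1}(\underline v)$ is a weak subsolution. We have $\underline v\le c_1d/2-\eps_1$ at $t=T/8$, $\underline v\le0$ on $\partial\Omega$, and $\underline v\le c_1d_0/2$ on $\{d=d_0\}$. By \eqref{a1} and comparison, $v\ge\underline v$ in the collar. Using \eqref{a1} outside it, we obtain
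\[
c_1d/4\le v\le Cd\qquad\text{in }[T/4,T]\times\Omega .
\]
The equation $v_t=mv^\alpha(\Delta v+h)$ is thus locally uniformly parabolic. Around a point with $d(x)=r$ we rescale $x$, $t$, $v$ by $r$, $r^{2-\alpha}$, $r$. Interior estimates \cite{LSU} then give, for $t\ge T/2$,
\begin{equation}\label{a2}
|\nabla v|\le C\ \text{ in }\Omega,\qquad|\nabla^2v|\le C/d\ \text{ where }d<d_0/2 .
\end{equation}

\emph{Step 2: a Hopf estimate.} Let $x_0\in\partial\Omega$, with inner normal $\mathbf n$, and let $t_*\in[T/2,T]$. For $r$ small put
\[
Q_r=(t_*-r^{2-\alpha},t_*]\times(\Omega\cap B(x_0,r)),\qquad A_r=\big(t_*-\tfrac12r^{2-\alpha},\ x_0+\tfrac r2\mathbf n\big).
\]
We claim that every continuous solution $Y\ge0$ of the linear equation $Y_t=mv^\alpha\Delta Y$ in $Q_r$ satisfies
\begin{equation}\label{hopf}
Y\ge c\,Y(A_r)\,d/r\qquad\text{in }Q_{r/8}.
\end{equation}
After rescaling, $r=1$, $t_*=0$, the boundary is almost flat, and $mv^\alpha$ is still comparable to $d^\alpha$. Let $(t',x')\in Q_{1/8}$. Let $B'\subset\Omega$ be the ball of radius $1/4$ tangent to $\partial\Omega$ at the point nearest to $x'$, and let $\xi$ now denote the distance to $\partial B'$. Then $\xi\le d$ in $B'$, with equality at $x'$. For each small $\xi_0$, the Harnack inequality \cite{KS} gives
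\[
Y\ge c(\xi_0)Y(A_1)\qquad\text{on }[-1/4,0]\times\{x\in B':\xi\ge\xi_0\}.
\]
On $[t'-1/8,t']\times\{x\in B':\xi<\xi_0\}$ consider
\[
\underline Y=\xi_0^{1-\alpha}\xi+\xi^{2-\alpha}-16\,\xi_0^{2-\alpha}(t'-t).
\]
If $\xi_0$ is fixed small enough, then $\Delta\underline Y\ge c\xi^{-\alpha}$, and so $mv^\alpha\Delta\underline Y\ge c'\ge\underline Y_t$. Moreover $\underline Y\le2$, and $\underline Y\le0$ when $\xi=0$ or $t=t'-1/8$. The maximum principle gives $Y\ge\frac12c(\xi_0)Y(A_1)\underline Y$ on this set. The two lower bounds prove \eqref{hopf} at $(t',x')$.

\emph{Step 3: the gradient of $v/d$.} Let $p$ be harmonic in $\Omega_0$, equal to $0$ on $\partial\Omega$ and to $1$ on $\{d=d_0\}$. The quotient $p/d$ is smooth and positive on $\overline{\Omega_0}$. Let $b_-$ and $b_+$ be the infimum and supremum of $v/p$ on $Q_r$. We apply \eqref{hopf} to $v-b_-p$ and to $b_+p-v$, whose sum at $A_r$ is at least $c(b_+-b_-)r$. This gives
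\[
\operatorname{osc}_{Q_{r/8}}(v/p)\le(1-c)\operatorname{osc}_{Q_r}(v/p).
\]
Hence $\operatorname{osc}_{Q_r}(v/p)\le Cr^{2\gamma}$ for some $\gamma\in(0,1/2)$.

Fix $t\ge T/2$ and $x$ with $r=d(x)$ small. There is a constant $b$, with $|b|\le C$, such that $|v-bp|\le Cr^{1+2\gamma}$ on $B(x,r/2)$ at time $t$. Interpolating with \eqref{a2}, we get $|\nabla(v-bp)(t,x)|\le Cr^\gamma$. Therefore $|\nabla(v/p)|\le Cd^{\gamma-1}$ near $\partial\Omega$, and the same bound holds for $\nabla(v/d)$. Away from $\partial\Omega$ it follows from \eqref{a2}.
\end{proof}

\section{Appendix 2}
\begin{proof}[Proof of Lemma \ref{weak}]
By \eqref{univ}, the sequence $(S_ty_j)_j$ is relatively compact in $H$ for each $t>0$. By a diagonal argument and \eqref{contr}, along a subsequence $S_ty_j\to u(t)$ for all $t>0$, where $u$ is a trajectory for $t>0$. Its norm in $H$ is bounded and nonincreasing, and its norm in $L^{m+1}$ is nonincreasing.

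We first show that $u(0+)$ exists, by an argument of Bruck \cite{Bru}. For $0<t<t'$, H\"older's inequality gives
\[
-\frac d{dt}\|u(t)-u(t')\|_H^2=2\int_\Omega\Phi(u(t))(u(t)-u(t'))\le4\int_\Omega|u(t)|^{m+1}=-2\frac d{dt}\|u(t)\|_H^2 .
\]
Hence $\|u(t)-u(t')\|_H^2\le2(\|u(t)\|_H^2-\|u(t')\|_H^2)$. So $u(t)$ converges in $H$ to some $u_*$ as $t\to0$, and $u(t)=S_tu_*$.

For any $z\in H$, \eqref{contr} gives
\[
\|u_*-z\|_H^2=\lim_{t\to0}\|u(t)-S_tz\|_H^2\le\sup_j\|y_j\|_H^2-2(y,z)_H+\|z\|_H^2 .
\]
Thus $(y-u_*,z)_H$ is bounded above as $z$ ranges over $H$, and $u_*=y$. This identifies the limit of every subsequence and proves the first assertion. The other two follow by letting the system evolve freely for a short time $t$, since $S_ty\to y$ as $t\to0$.
\end{proof}

\section{Conclusion}
One force, acting in an arbitrary open set during an arbitrarily short time, makes the porous medium equation approximately controllable. It also drives every state exactly onto every trajectory which fills the domain. Our method does not cover targets which still have a free boundary at time $T$, nor sign-changing targets, nor the zero trajectory. The global step is not constructive and gives no estimate of the cost of the control. The minimal time under the constraint $u\ge0$ remains to be determined.

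\end{document}
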